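\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{step}{Proposition}
\renewcommand{\thestep}{\Alph{step}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\He}{\mathbb H}
\newcommand{\HZ}{\mathbb H_{\mathbb Z}}
\newcommand{\rk}{\operatorname{rank}}

\title[Metric lattices and the Heisenberg group]{A vertical versus horizontal
inequality for metric lattices and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an endpoint Poincar\'e inequality for lattice-valued functions on the
Heisenberg group. Let $X,Y$ be the standard generators of the discrete
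Heisenberg group $\HZ$ and let $Z$ be their commutator. There is an absolute
constant $C$ such that, for every metric lattice $(L,d)$, distributive or not,
and every $f:\HZ\to L$ that is constant outside a finite set,
\[
\Big(\sum_{t=1}^\infty\frac1{t^3}\Big(\sum_{h}d(f(hZ^t),f(h))\Big)^4\Big)^{1/4}
\le C\sum_{h}\big(d(f(hX),f(h))+d(f(hY),f(h))\big).
\]
This extends a theorem of Naor and Young on real-valued functions.

As an application, we show that the Heisenberg group has no bi-Lipschitz
embedding into the rank metric over any field. The least distortion of its ball
of radius $n$, in matrices of unrestricted size, has exact order
$(\log n)^{1/4}$.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

The Heisenberg group is a standard test case in the theory of metric
embeddings. It is a doubling space, and yet, as Semmes \cite{Se} deduced from
Pansu's differentiation theorem \cite{Pa}, it has no bi-Lipschitz embedding into
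Euclidean space. For uniformly convex targets, sharp quantitative forms of this
fact are due to Austin, Naor and Tessera \cite{ANT} and to Lafforgue and Naor
\cite{LaN}.

The target $L_1$ is more delicate, since Lipschitz maps into it need not be
differentiable anywhere. Lee and Naor \cite{LeN} conjectured that the Heisenberg
group does not embed into $L_1$, in connection with the Sparsest Cut problem.
Cheeger and Kleiner proved this in \cite{CK1}, and again in \cite{CK2}. Cheeger,
Kleiner and Naor \cite{CKN} showed that the distortion of the ball of radius $n$
is at least a small power of $\log n$. The right exponent was found by Naor and
Young. It is $1/2$ in dimensions five and higher \cite{NY1}, and $1/4$ in
dimension three \cite{NY2}. For other nilpotent groups, see \cite{EG}. Our
starting point is the three-dimensional result, whose notation is explained in
Section~2.

\begin{theorem}[\cite{NY2}]\label{NY}
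There is a constant $C$ such that every smooth compactly supported
$F:\He\to\R$ satisfies
\[
\Big(\int_0^\infty\Big(\int_\He|F(xZ^s)-F(x)|\,dx\Big)^4\frac{ds}{s^3}\Big)^{1/4}
\le C\int_\He|\nabla_\He F|\,dx,
\]
where $\nabla_\He$ is the horizontal gradient. Moreover, the least distortion in
$\ell_1$ of the ball $B_n$ of radius $n\ge2$ in $\HZ$ is bounded above and below
by constant multiples of $(\log n)^{1/4}$.
\end{theorem}

Finite subsets of $L_1$ are, up to scaling and an arbitrarily small error,
subsets of Hamming cubes. The non-commutative counterpart of the Hamming distance
is the \emph{rank metric} $\rk(A-B)$ on matrices over a field. It is basic to von
Neumann's continuous geometry \cite{vN}, to coding theory \cite{De}, and to the
theory of linear sofic groups \cite{AP}. One may ask whether the Heisenberg group
embeds into it. To our knowledge this has been open for every field, and no
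doubling space has been shown to fail to embed.

The proofs cited above do not apply to this question. They begin by writing an
$L_1$-metric as a superposition of cuts, and then study the geometry of a single
set. Rank metrics admit no such representation, even up to a constant factor
(Remark~\ref{notL1}). There is also no target norm in which to differentiate.

We answer the question in the negative and determine the optimal distortion. The
natural setting is that of metric lattices in the sense of Birkhoff \cite{Bi}.
The space $L_1$ is a distributive metric lattice, while rank metrics sit inside
lattices of subspaces, which are only modular. We show that the inequality of
Theorem~\ref{NY} holds for functions with values in any metric lattice
(Theorems~\ref{main} and~\ref{discrete}). It follows that, over every field,
\begin{equation}\label{intro}
\text{the least distortion of $B_n$ in the rank metric is of order }
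(\log n)^{1/4}
\end{equation}
(Theorem~\ref{rank}). The same holds for the Bruhat--Tits buildings of the groups
$GL_N$ with their $\ell_1$-distance, and for support metrics on finite von
Neumann algebras.

As in \cite{CK2,CKN}, and in the coarse differentiation arguments of
\cite{EFW,LR}, we measure the failure of horizontal lines to be mapped to
geodesics, and use that this failure is summable over the scales. The new
ingredient is an inequality for finitely many elements of a lattice
(Proposition~\ref{propA}), which replaces the structure theory of monotone sets.
To prove it, we project a distant point onto the interval spanned by two given
elements, and follow the projection while the point makes half a turn around
them. The argument is elementary. In particular, it gives a short proof of the
inequality in Theorem~\ref{NY}. We use \cite{NY2} only for the matching upper
bound in \eqref{intro}.

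Section~1 contains the facts on metric lattices that we need, and Section~2 those
on the Heisenberg group. The main inequality is proved in Section~3 for the
continuous group and transferred to the discrete group in Section~4. The
applications to embeddings are in Section~5.

\section{Metric lattices and preliminary results}

Our reference for this section is \cite[Chapter~X]{Bi}.

\begin{definition}
A \emph{metric lattice} is a lattice $L$ together with a strictly increasing
function $v:L\to\R$ such that
\[
v(x\vee y)+v(x\wedge y)=v(x)+v(y),\qquad x,y\in L .
\]
Its distance is $d(x,y)=v(x\vee y)-v(x\wedge y)$.
\end{definition}

The function $d$ is a metric, and $L$ is modular: if $x\le z$, then
$x\vee(y\wedge z)=(x\vee y)\wedge z$. Reversing the order and replacing $v$ by
$-v$ gives the \emph{dual} metric lattice, which has the same distance. Two
examples are real $L_1$, with $v$ the integral, and the subspaces of a
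finite-dimensional vector space, with $v$ the dimension.

It is convenient to split the distance into two halves. Put
\[
\delta(x,y)=v(x\vee y)-v(y)=v(x)-v(x\wedge y),
\]
so that $d(x,y)=\delta(x,y)+\delta(y,x)$. Passing to the dual lattice exchanges
the two arguments of $\delta$. The two formulas show that $\delta$ is increasing
in $x$ and decreasing in $y$. Since
$\delta(x\vee x',y)=\delta(x,x'\vee y)+\delta(x',y)$, it follows that
\begin{equation}\label{sub}
\delta(x\vee x',y)\le\delta(x,y)+\delta(x',y),\qquad
\delta(x,y)\le\delta(x,x')+\delta(x',y).
\end{equation}

In any pseudometric space we write
\[
[x,y,z]=\tfrac12\big(d(x,y)+d(y,z)-d(x,z)\big)\ge0
\]
for the \emph{excess}, which vanishes when $y$ lies between $x$ and $z$. In a
metric lattice we have $d(x,y)=v(x)+v(y)-2v(x\wedge y)$. Hence
$[x,y,z]=v(y)-v(x\wedge y)-v(y\wedge z)+v(x\wedge z)$, which can be rewritten as
\begin{equation}\label{excess}
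[x,y,z]=\delta\big(y,(x\wedge y)\vee(y\wedge z)\big)+\delta(x\wedge z,y).
\end{equation}

For the rest of this section we fix $a,b\in L$. The projection onto the interval
from $a\wedge b$ to $a\vee b$ is
\[
P(c)=(a\wedge b)\vee\big(c\wedge(a\vee b)\big)
=\big((a\wedge b)\vee c\big)\wedge(a\vee b).
\]
The two expressions agree by modularity, so $P$ is the same map in $L$ and in its
dual. In a distributive lattice, $P(c)$ is the median of $a$, $b$ and $c$. We
also set
\[
E(c,c')=[c,a,c']+[c,b,c'].
\]

The first lemma says that if $a$ and $b$ are both almost between $c$ and $c'$,
then the distributive law almost holds for $a,b,c$, and the projections of $c$
and $c'$ are almost as far apart as possible.

\begin{lemma}\label{distrib}
For all $c,c'\in L$,
\begin{itemize}
\item[(i)] $\delta\big(c\wedge(a\vee b),(c\wedge a)\vee(c\wedge b)\big)\le E(c,c')$;
\item[(ii)] $d(a,b)\le d(P(c),P(c'))+2E(c,c')$.
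\end{itemize}
\end{lemma}

\begin{proof}
Let
\[
p=(a\wedge c)\vee(b\wedge c),\qquad p'=(a\wedge c')\vee(b\wedge c'),
\qquad\gamma=\delta(a\vee b,p\vee p').
\]
For $w=a,b$ we have $p\vee p'\ge(w\wedge c)\vee(w\wedge c')$. So \eqref{sub} and
\eqref{excess} give
\begin{equation}\label{gamma}
\gamma+\delta(c\wedge c',a)\le E(c,c').
\end{equation}

(i) Let $x=c\wedge(a\vee b)$ and $y=c\wedge(p\vee p')$. Then
$y=x\wedge(p\vee p')$, and therefore $\delta(x,y)=\delta(x,p\vee p')\le\gamma$.
Since $p\le c$, modularity gives $y=p\vee(c\wedge p')\le p\vee(c\wedge c')$.
Hence
\[
\delta(y,p)\le\delta(c\wedge c',p)\le\delta(c\wedge c',a\wedge c)
=\delta(c\wedge c',a).
\]
Adding the two estimates and using \eqref{gamma}, we get
$\delta(x,p)\le E(c,c')$.

(ii) We have $p\le P(c)$ and $p'\le P(c')$. Thus
\[
v(a\vee b)-v(P(c)\vee P(c'))\le\gamma\le E(c,c').
\]
In the dual lattice the same inequality reads
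\[
v(P(c)\wedge P(c'))-v(a\wedge b)\le E(c,c').
\]
The sum of these two inequalities is (ii).
\end{proof}

The second lemma shows that the projection hardly changes when $c$ is moved
towards both $a$ and $b$.

\begin{lemma}\label{move}
For all $c,c',u\in L$,
\[
d(P(c),P(u))\le[a,u,c]+[b,u,c]+2E(c,c').
\]
\end{lemma}

\begin{proof}
Since $a\wedge b\le P(u)$, we obtain from \eqref{sub} and
Lemma~\ref{distrib}(i) that
\begin{align*}
\delta(P(c),P(u))&\le\delta\big(c\wedge(a\vee b),P(u)\big)\\
&\le E(c,c')+\delta(a\wedge c,P(u))+\delta(b\wedge c,P(u)).
\end{align*}
For $w=a,b$ we have $w\wedge u\le P(u)$, and so
\[
\delta(w\wedge c,P(u))\le\delta(w\wedge c,w\wedge u)=\delta(w\wedge c,u).
\]
This proves the first of the inequalities
\begin{align*}
\delta(P(c),P(u))&\le E(c,c')+\delta(a\wedge c,u)+\delta(b\wedge c,u),\\
\delta(P(u),P(c))&\le E(c,c')+\delta(u,a\vee c)+\delta(u,b\vee c).
\end{align*}
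The second is the first one applied in the dual lattice. Finally,
$(w\wedge u)\vee(u\wedge c)\le w\vee c$, so \eqref{excess} yields
\[
\delta(w\wedge c,u)+\delta(u,w\vee c)\le[w,u,c].
\]
The lemma follows by addition.
\end{proof}

We close the section by relating matrices to lattices. Let $\F$ be a field. For
$A\in M_N(\F)$, let $G_A=\{(\xi,A\xi):\xi\in\F^N\}$ be its graph. Then
$\dim G_A=N$ and $\dim(G_A\cap G_B)=\dim\ker(A-B)$. In the lattice of subspaces
of $\F^{2N}$ we therefore have
\begin{equation}\label{graph}
d(G_A,G_B)=2\rk(A-B).
\end{equation}

\begin{remark}\label{notL1}\upshape
Results on $L_1$ do not transfer to the rank metric by an embedding. Indeed, a
standard spectral gap argument shows that $M_N(\F_q)$ has distortion at least
$(N-1)/2$ in $L_1$. Let $A,B$ be uniform random matrices and $\xi,\zeta$ uniform
random vectors, all independent. The Fourier coefficient of the law of
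$\xi\zeta^T$ at a matrix of rank $r$ is $q^{-r}$. By Parseval's identity,
\[
\E|g(A)-g(B)|\le2\,\E|g(A+\xi\zeta^T)-g(A)|
\]
for every indicator function $g$. The cut decomposition extends this to
$L_1$-valued $g$. On the other hand, $\rk(\xi\zeta^T)\le1$, while
$\E\rk(A-B)\ge N-1$ because $\ker(A-B)$ has at most two elements on average.
\end{remark}

\section{The Heisenberg group and averaged distances}

The Heisenberg group $\He$ is $\R^2\times\R$ with the product
\[
(p,s)(q,t)=\big(p+q,\;s+t+\tfrac12\det(p,q)\big).
\]
Lebesgue measure is invariant under left and right translations. Elements of the
form $(p,0)$ are called \emph{horizontal}. The elements $Z^t=(0,t)$, $t\in\R$,
form the centre. A rotation of $\R^2$ by an angle $\theta$ induces an
automorphism $\rho_\theta$ of $\He$ which fixes the centre.

The discrete Heisenberg group $\HZ$ is the subgroup generated by $X=((1,0),0)$
and $Y=((0,1),0)$. We have $XYX^{-1}Y^{-1}=Z^1=Z$. Let $|h|$ be the word length
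with respect to $X^{\pm1},Y^{\pm1}$, let $d_W(g,h)=|g^{-1}h|$, and let
$B_n=\{h:|h|\le n\}$. We write $\alpha\lesssim\beta$ if $\alpha\le C\beta$ with
an absolute constant $C$, and $\alpha\approx\beta$ if also
$\beta\lesssim\alpha$. It is well known (see \cite{Bl}) that, for positive
integers $n$ and $t$,
\begin{equation}\label{growth}
\#B_n\approx n^4,\qquad|Z^t|\approx\sqrt t.
\end{equation}

Let $L$ be a metric lattice. We call $F:\He\to L$ \emph{measurable} if
$(x,y)\mapsto d(F(x),F(y))$ is a Borel function.

\begin{definition}
For a measurable map $F:\He\to L$, put
\[
\psi_F(g)=\int_\He d(F(xg),F(x))\,dx,\qquad
\Lambda(F)=\sup_{p\ne0}\frac{\psi_F((p,0))}{|p|}.
\]
\end{definition}

By invariance of the measure, $\psi_F(g^{-1})=\psi_F(g)$ and
$\psi_F(gh)\le\psi_F(g)+\psi_F(h)$. If $F$ is real-valued, smooth and compactly
supported, then $\Lambda(F)\le\int|\nabla_\He F|$.

Suppose that $\Lambda=\Lambda(F)<\infty$. The \emph{averaged distance} of $F$ is
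\begin{equation}\label{average}
\begin{split}
\varrho(g,h)&=\frac1{2\pi}\int_0^{2\pi}\!\int_\He
d\big(F(x\rho_\theta(g)),F(x\rho_\theta(h))\big)\,dx\,d\theta\\
&=\frac1{2\pi}\int_0^{2\pi}\psi_F(\rho_\theta(g^{-1}h))\,d\theta .
\end{split}
\end{equation}
It is finite, because horizontal elements generate $\He$. It is a pseudometric,
invariant under left translations and under rotations, and
$\varrho(1,Z^t)=\psi_F(Z^t)$. On horizontal elements it has the form
\[
\varrho(1,(p,0))=\varphi(|p|).
\]
The function $\varphi$ is subadditive and $\Lambda$-Lipschitz on $[0,\infty)$,
with $\varphi(0)=0$.

The one geometric fact that we need is that a small vertical displacement of the
end of a long horizontal segment has only a second order cost.

\begin{lemma}\label{second}
If $(q,t)\in\He$ and $|q|\ge\lambda>0$, then
\[
\varrho(1,(q,t))\le2\varphi(\lambda/2)
+\Lambda\Big(|q|-\lambda+\frac{8t^2}{\lambda^3}\Big).
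\]
\end{lemma}

\begin{proof}
Choose $m\in\R^2$ orthogonal to $q$ with $\det(q,m)=-2t$, so that
$|m|=2|t|/|q|$. Then
\[
(q,t)=(q/2+m,0)\,(q/2-m,0).
\]
Both factors have the same Euclidean length $\ell$, and
\[
\lambda\le2\ell=\Big(|q|^2+\frac{16t^2}{|q|^2}\Big)^{1/2}
\le|q|+\frac{8t^2}{\lambda^3}.
\]
Hence
$\varrho(1,(q,t))\le2\varphi(\ell)\le2\varphi(\lambda/2)+\Lambda(2\ell-\lambda)$.
\end{proof}

\section{Main results: the continuous case}

We keep the notation of the two preceding sections.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that, for every metric lattice $L$ and
every measurable map $F:\He\to L$,
\[
\Big(\int_0^\infty\sup_{0\le t\le s}\psi_F(Z^t)^4\,\frac{ds}{s^3}\Big)^{1/4}
\le C\Lambda(F).
\]
\end{theorem}

We may assume that $\Lambda=\Lambda(F)$ is finite. For $R>0$ define
\[
\Delta(R)=\frac{\varphi(R/4)}{R/4}-\frac{\varphi(2R)}{2R}.
\]
By subadditivity, $0\le\Delta(R)\le\Lambda$. This quantity measures how far the
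images of horizontal segments of length $2R$ are from being geodesics.

The proof has three steps, which we state as separate propositions. The first is
the inequality in the lattice. The second applies it at one scale, and the third
sums over the scales.

\begin{step}\label{propA}
Let $K\ge1$ be an integer. Let $a$, $b$, $u_0,\dots,u_{K-1}$ and
$c_0,\dots,c_{2K-1}$ be elements of a metric lattice, and put $c_{2K}=c_0$. Then
\begin{equation}\label{turn}
d(a,b)\le\sum_{w=a,b}\ \sum_{k=0}^{K-1}
\Big(6[c_k,w,c_{k+K}]+[w,u_k,c_k]+[w,u_k,c_{k+1}]\Big).
\end{equation}
\end{step}

\begin{proof}
Write $E_k=E(c_k,c_{k+K})$ for $0\le k\le K$, and note that $E_K=E_0$. By
Lemma~\ref{distrib}(ii) and the triangle inequality,
\begin{align*}
d(a,b)&\le2E_0+d(P(c_0),P(c_K))\\
&\le2E_0+\sum_{k=0}^{K-1}\big(d(P(c_k),P(u_k))+d(P(u_k),P(c_{k+1}))\big).
\end{align*}
For $j=k,k+1$, Lemma~\ref{move} gives
\[
d(P(c_j),P(u_k))\le[a,u_k,c_j]+[b,u_k,c_j]+2E_j.
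\]
The terms $E_j$ contribute in total
$2E_0+4\sum_{k=0}^{K-1}E_k\le6\sum_{k=0}^{K-1}E_k$.
\end{proof}

Inequality \eqref{turn} is linear in the distances. We may therefore apply it to
the values of $g\mapsto F(x\rho_\theta(g))$ and integrate in $x$ and $\theta$. By
\eqref{average}, it then holds for arbitrary points of the pseudometric space
$(\He,\varrho)$.

\begin{step}\label{propB}
For every $R>0$, every integer $K\ge1$ and every $0\le t\le R^2/K$,
\[
\psi_F(Z^t)\le1152\,\frac{\Lambda R}{K}+16\,KR\,\Delta(R).
\]
\end{step}

\begin{proof}
Let $e_k=(\cos(\pi k/K),\sin(\pi k/K))$ for $k\in\Z$. We apply \eqref{turn} in
$(\He,\varrho)$ to the points
\[
a=1,\qquad b=Z^t,\qquad c_k=(Re_k,0),\qquad u_k=(\tfrac12Re_k,0).
\]
Set
\[
\kappa=\frac{\varphi(R/4)}{R/4},\qquad\eta=\frac{64\Lambda R}{K^2},\qquad
\varepsilon=2R\Delta(R).
\]
Thus $2\varphi(R/4)=\kappa R/2$ and $2\varphi(R/2)\le\kappa R$.

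We first estimate the relevant distances from above. Let $w$ be $a$ or $b$. The
elements $w^{-1}c_k$ and $w^{-1}u_k$ have horizontal parts of lengths $R$ and
$R/2$, and vertical parts of modulus at most $R^2/K$. Lemma~\ref{second}, with
$\lambda=R$ and $\lambda=R/2$ respectively, gives
\begin{equation}\label{up1}
\varrho(w,c_k)\le\kappa R+\eta,\qquad\varrho(w,u_k)\le\tfrac12\kappa R+\eta.
\end{equation}
Next, let $j$ be $k$ or $k+1$, and put $\vartheta=\pi(j-k)/K$. Write
$u_k^{-1}c_j=(q,s)$. Then
\[
|q|^2=\tfrac14R^2+R^2(1-\cos\vartheta),\qquad
|s|=\tfrac14R^2|\sin\vartheta|.
\]
So $0\le|q|-R/2\le R\vartheta^2/2$ and $8s^2/(R/2)^3\le4R\vartheta^2$. Since
$9\pi^2/2<64$, Lemma~\ref{second} with $\lambda=R/2$ gives
\begin{equation}\label{up2}
\varrho(u_k,c_j)\le\tfrac12\kappa R+\eta.
\end{equation}

For the estimates from below, note that $c_k^{-1}c_{k+K}=(-2Re_k,0)$ is
horizontal. Hence
\begin{equation}\label{low1}
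\varrho(c_k,c_{k+K})=\varphi(2R)=2\kappa R-\varepsilon.
\end{equation}
Together with \eqref{up1}, this implies
\begin{equation}\label{low2}
\varrho(w,c_j)\ge\varrho(c_j,c_{j+K})-\varrho(w,c_{j+K})
\ge\kappa R-\varepsilon-\eta.
\end{equation}

From \eqref{up1}--\eqref{low2}, the excesses with respect to $\varrho$ satisfy
\[
[c_k,w,c_{k+K}]\le\eta+\tfrac12\varepsilon,\qquad
[w,u_k,c_j]\le\tfrac32\eta+\tfrac12\varepsilon .
\]
Each of the $2K$ summands in \eqref{turn} is therefore at most
$9\eta+4\varepsilon$. We conclude that
\[
\psi_F(Z^t)=\varrho(a,b)\le K(18\eta+8\varepsilon),
\]
which is the stated bound.
\end{proof}

\begin{step}\label{propC}
We have $\displaystyle\int_0^\infty\Delta(R)\,\frac{dR}R\le\Lambda\log8$.
\end{step}

\begin{proof}
The function $\Phi(r)=\varphi(r)/r$ takes its values in $[0,\Lambda]$. For
$0<R_0<R_1$,
\[
\int_{R_0}^{R_1}\Delta(R)\,\frac{dR}R
=\int_{R_0/4}^{2R_0}\Phi(r)\,\frac{dr}r-\int_{R_1/4}^{2R_1}\Phi(r)\,\frac{dr}r
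\le\Lambda\log8.
\]
Since $\Delta\ge0$, we may let $R_0\to0$ and $R_1\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
If $\Lambda=0$, then $\psi_F=0$. Otherwise we rescale $v$ so that $\Lambda=1$.
Put
\[
V(s)=s^{-1/2}\sup_{0\le t\le s}\psi_F(Z^t),\qquad M=2304.
\]
Proposition~\ref{propB} with $K=4^j$ and $R=2^j\sqrt s$ gives
\begin{equation}\label{allj}
V(s)\le\tfrac12M\,2^{-j}+16\cdot8^j\,\Delta(2^j\sqrt s),\qquad j=0,1,2,\dots
\end{equation}
The case $j=0$ shows that $V(s)\le M$. If $V(s)>0$, let $j\ge1$ be the integer
with $M2^{-j}<V(s)\le M2^{1-j}$. For this $j$, \eqref{allj} forces
$\Delta(2^j\sqrt s)>16^{-j}$. Consequently, for every $s>0$,
\[
V(s)^4\le16M^4\sum_{j\ge1}16^{-j}\,\mathbf 1_{\{\Delta(2^j\sqrt s)>16^{-j}\}}.
\]
We integrate against $ds/s$ and substitute $R=2^j\sqrt s$ in the $j$-th term.
This gives
\begin{align*}
\int_0^\infty V(s)^4\,\frac{ds}s
&\le32M^4\int_0^\infty\sum_{j\ge1}16^{-j}\,
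\mathbf 1_{\{16^{-j}<\Delta(R)\}}\,\frac{dR}R\\
&\le64M^4\int_0^\infty\Delta(R)\,\frac{dR}R .
\end{align*}
By Proposition~\ref{propC}, the right-hand side is at most $64M^4\log8$.
\end{proof}

\begin{remark}\upshape
For $L=\R$, Theorem~\ref{main} contains the inequality of Theorem~\ref{NY}.
Already in that case the exponent $4$ cannot be lowered \cite{NY2}.
\end{remark}

\section{Passage to the discrete case}

For a map $f:\HZ\to L$, write
\[
H(f)=\sum_{h\in\HZ}\big(d(f(hX),f(h))+d(f(hY),f(h))\big).
\]

\begin{theorem}\label{discrete}
There is an absolute constant $C$ such that, for every metric lattice $L$ and
every $f:\HZ\to L$ that is constant outside a finite set,
\[
\Big(\sum_{t=1}^\infty\frac1{t^3}
\Big(\sum_{h\in\HZ}d(f(hZ^t),f(h))\Big)^4\Big)^{1/4}\le C\,H(f).
\]
\end{theorem}

\begin{proof}
Let $Q=[0,1)^3\subset\He$. Every $x\in\He$ can be written uniquely as
$x=\sigma(x)y$ with $\sigma(x)\in\HZ$ and $y\in Q$. Put $F(x)=f(\sigma(x))$. This
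map takes finitely many values, each on a Borel set, so it is measurable. For
$g\in\He$,
\begin{equation}\label{cells}
\psi_F(g)=\int_Q\sum_{h\in\HZ}d\big(f(h\sigma(yg)),f(h)\big)\,dy.
\end{equation}
If $t$ is an integer, then $\sigma(yZ^t)=Z^t$ for all $y\in Q$. Hence
\begin{equation}\label{vertical}
\psi_F(Z^t)=\sum_{h\in\HZ}d(f(hZ^t),f(h)).
\end{equation}

We claim that $\Lambda(F)\lesssim H(f)$. Let $g=(p,0)$ with $|p|\le1$, and let
$y\in Q$. The Euclidean distance from $y$ to $yg$ is at most $2|p|$. So
$|\sigma(yg)|\lesssim1$, and $\sigma(yg)=1$ except for $y$ in a subset of $Q$ of
measure at most $12|p|$. By the triangle inequality, the sum in \eqref{cells} is
at most $|\sigma(yg)|\,H(f)$. Thus $\psi_F((p,0))\lesssim|p|\,H(f)$ for
$|p|\le1$. Subadditivity extends this bound to all $p$, which proves the claim.

Finally, for every integer $t\ge1$,
\[
\frac{\psi_F(Z^t)^4}{t^3}
\le8\int_t^{t+1}\sup_{0\le t'\le s}\psi_F(Z^{t'})^4\,\frac{ds}{s^3}.
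\]
We sum over $t$ and use \eqref{vertical} and Theorem~\ref{main}.
\end{proof}

Maps defined only on a ball cannot be multiplied by a cutoff function in our
setting. A sharp truncation is enough, however.

\begin{corollary}\label{compression}
There are absolute constants $c,C>0$ with the following property. Let $L$ be a
metric lattice, let $n\ge1/c$, and let $\omega:[0,\infty)\to[0,\infty)$ be
nondecreasing. Suppose that $f:B_n\to L$ satisfies
\[
\omega(d_W(g,h))\le d(f(g),f(h))\le d_W(g,h),\qquad g\ne h.
\]
Then
\[
\int_1^{cn}\Big(\frac{\omega(r)}r\Big)^4\,\frac{dr}r\le C.
\]
\end{corollary}

\begin{proof}
We take $c$ small, so that $n$ is large. By \eqref{growth}, there is an integer
$m\in[n/2,n]$ with $\#(B_m\setminus B_{m-1})\lesssim n^3$. Let $\tilde f$ be
equal to $f$ on $B_m$ and to $f(1)$ elsewhere. An edge of the Cayley graph inside
$B_m$ contributes at most $1$ to $H(\tilde f)$. An edge leaving $B_m$ has an
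endpoint in $B_m\setminus B_{m-1}$ and contributes at most $m$. Hence
$H(\tilde f)\lesssim n^4$.

By \eqref{growth}, there are absolute constants $c_1,c_2\in(0,1]$ such that
\[
c_1\sqrt t\le|Z^t|\le n/4\qquad\text{for }1\le t\le T:=\lfloor c_2n^2\rfloor.
\]
For such $t$ and for $|h|\le n/4$, both $h$ and $hZ^t$ lie in $B_m$. Therefore
\[
\sum_{h\in\HZ}d(\tilde f(hZ^t),\tilde f(h))\gtrsim n^4\,\omega(c_1\sqrt t).
\]
Theorem~\ref{discrete} now gives
$\sum_{t\le T}t^{-3}\omega(c_1\sqrt t)^4\lesssim1$. For $t\ge2$, the integral of
$\omega(r)^4r^{-5}$ over $[c_1\sqrt{t-1},c_1\sqrt t]$ is at most an absolute
multiple of $t^{-3}\omega(c_1\sqrt t)^4$. These intervals, for $2\le t\le T$,
cover $[1,cn]$ if $c$ is small enough.
\end{proof}

\section{Applications: optimal order of growth of the distortion in the rank
metric}

A map $f$ from a metric space $(M,d_M)$ to a metric space $(M',d_{M'})$ has
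\emph{distortion at most $D$} if, for some $\lambda>0$,
\[
\lambda\,d_M(x,y)\le d_{M'}(f(x),f(y))\le D\lambda\,d_M(x,y),\qquad x,y\in M.
\]
For a field $\F$, let $c_\F(M)$ be the infimum of the distortions of all maps
from $M$ into $M_N(\F)$ with the rank metric, over all sizes $N$.

\begin{theorem}\label{rank}
Let $n\ge2$, and equip $B_n$ with the metric $d_W$.
\begin{itemize}
\item[(i)] Every map from $B_n$ into a metric lattice has distortion
$\gtrsim(\log n)^{1/4}$. In particular, neither $\HZ$ nor $\He$ with its
Carnot--Carath\'eodory metric admits a bi-Lipschitz embedding into a metric
lattice.
\item[(ii)] For every field $\F$,
\[
c_\F(B_n)\approx(\log n)^{1/4},
\]
with constants that do not depend on $\F$.
\end{itemize}
\end{theorem}

\begin{proof}
(i) Let $f$ have distortion at most $D$. After rescaling $v$, it satisfies the
hypothesis of Corollary~\ref{compression} with $\omega(r)=r/D$. Hence
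$\log(cn)\le CD^4$ for $n\ge1/c$. Since $D\ge1$, the bound follows for all
$n\ge2$. The statement on $\He$ follows because the Carnot--Carath\'eodory metric
is equivalent to $d_W$ on $\HZ$.

(ii) The lower bound follows from (i) and \eqref{graph}. For the upper bound,
Theorem~\ref{NY} provides an embedding of $B_n$ into $\ell_1$ with distortion
$\lesssim(\log n)^{1/4}$. A finite $\ell_1$-metric is a nonnegative combination
of cut metrics \cite{DL}. Approximating the coefficients by rational numbers and
clearing denominators, we obtain a map into a Hamming cube $\{0,1\}^N$ with at
most twice this distortion. The Hamming cube is isometric to the set of diagonal
matrices in $M_N(\F)$ with entries $0$ and $1$.
\end{proof}

The balls $B_n$ are uniformly doubling, and $\#B_n\approx n^4$. Lee and Naor
\cite{LeN} showed that $d_W$ is equivalent to a metric of negative type, that is,
to a metric whose square root embeds isometrically into Hilbert space. This gives
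the following consequence.

\begin{corollary}
For arbitrarily large $k$, there is a $k$-point metric space $M$ of negative
type, with doubling constant bounded independently of $k$, such that
$c_\F(M)\gtrsim(\log k)^{1/4}$ for every field $\F$.
\end{corollary}

Theorem~\ref{rank}(i) applies to other non-distributive targets as well. We
record two of them.

Let $\mathbb K$ be a field with a discrete valuation, with valuation ring
$\mathcal O$ and uniformizer $\pi$. The vertices of the extended Bruhat--Tits
building of $GL_N(\mathbb K)$ are the finitely generated $\mathcal O$-submodules
that span $\mathbb K^N$. Any two of them can be written as
$U=\bigoplus_i\mathcal O\xi_i$ and $U'=\bigoplus_i\pi^{k_i}\mathcal O\xi_i$ for
some basis $(\xi_i)$. Their $\ell_1$-distance is $\sum_i|k_i|$.

Let $\mathcal M$ be a von Neumann algebra with a faithful normal finite trace
$\tau$. The \emph{support metric} on $\mathcal M$ is $\tau(s(x-y))$, where $s(x)$
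is the projection onto $(\ker x)^\perp$.

\begin{corollary}
For each of the following two classes of targets, the least distortion of $B_n$,
$n\ge2$, in a member of the class is of order $(\log n)^{1/4}$:
\begin{itemize}
\item[(a)] the vertex sets of the extended buildings of $GL_N(\mathbb K)$,
$N\ge1$, with the $\ell_1$-distance;
\item[(b)] finite von Neumann algebras $(\mathcal M,\tau)$ with the support
metric.
\end{itemize}
\end{corollary}

\begin{proof}
In (a), the vertices form a lattice under sum and intersection. Fix a vertex
$U_0$ and let
\[
v(U)=\operatorname{length}\big(U/(U\cap U_0)\big)
-\operatorname{length}\big(U_0/(U\cap U_0)\big).
\]
This makes them a metric lattice whose distance is the $\ell_1$-distance.

In (b), the projections of $M_2(\mathcal M)$ form a metric lattice with
$v=\operatorname{Tr}\otimes\tau$, by Kaplansky's formula
$e\vee e'-e\sim e'-e\wedge e'$ (see \cite[Chapter~V]{Ta}). Let
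$g_x\in M_2(\mathcal M)$ be the projection onto the graph of $x\in\mathcal M$.
Then $v(g_x)=\tau(1)$. The projection $g_x\wedge g_y$ corresponds to the graph of
$x$ restricted to $\ker(x-y)$, so $v(g_x\wedge g_y)=\tau(1-s(x-y))$. Hence
$d(g_x,g_y)=2\tau(s(x-y))$.

The lower bounds now follow from Theorem~\ref{rank}(i). Both classes contain all
Hamming cubes isometrically, so the upper bounds follow as in
Theorem~\ref{rank}(ii).
\end{proof}

\begin{remark}\upshape
The discrete Heisenberg groups of dimension five and higher contain $\HZ$ as an
undistorted subgroup. Theorem~\ref{rank} therefore gives the lower bound
$(\log n)^{1/4}$ for their balls too. The Euclidean embedding of doubling spaces
from \cite{GKL} gives the upper bound $(\log n)^{1/2}$, with a constant depending
on the dimension, and this is the right order for $L_1$ by \cite{NY1}. Our
argument does not determine the order for the rank metric in those dimensions.
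\end{remark}

\end{document}
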